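\documentclass[letterpaper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\Cs}{\mathscr{C}}\newcommand{\Ts}{\mathscr{T}}\newcommand{\Os}{\mathscr{O}}
\newcommand{\Ns}{\mathscr{N}}\newcommand{\Qs}{\mathscr{Q}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}}\newcommand{\Gm}{\mathbb{G}_m}\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\mm}{\mathfrak{m}}\newcommand{\HH}{\mathrm{H}}
\newcommand{\KU}{\mathrm{KU}}\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\ShBr}{\mathbf{Br}}\newcommand{\Shbr}{\mathbf{br}}\newcommand{\Shbw}{\mathbf{bw}}
\newcommand{\br}{\mathrm{br}}\newcommand{\pic}{\mathrm{pic}}\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\kos}{/\!/}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Hom}{Hom}
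\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\title{The h-topology, local triviality, and Brauer groups of\\ nonconnective ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
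\noindent
We prove that every Azumaya algebra over a rational commutative ring spectrum, connective or not,
becomes trivial or Clifford after a descendable extension, and that this fails at chromatic height
one. We deduce a cohomological description of the Picard and Brauer groups of all rational
commutative ring spectra. As an application, we show that singularities create non-algebraic Brauer
classes on even periodic rings, and we classify these classes in the Artinian case.

\paragraph{Mathematics Subject Classification 2020:} 14F22, 14F20, 55P43, 13D03.
\end{abstract}

\tableofcontents

\section{Introduction}

The Brauer group $\Br(R)$ of a commutative ring spectrum $R$ consists of the Morita classes of
Azumaya $R$-algebras or, what is the same, of the invertible compactly generated $R$-linear stable
$\infty$-categories \cite{BRS,Toen,AG}. As for ordinary rings, it can be computed by cohomology once
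its elements are known to be locally trivial in a manageable topology. For connective $R$ the
\'etale topology suffices, by a theorem of To\"en \cite{Toen} and its spectral version due to
Antieau and Gepner \cite{AG}.

Without connectivity, two things go wrong. First, the graded field $\CC[u^{\pm1}]$, with $|u|=2$,
carries a nontrivial Azumaya algebra: the \emph{Clifford algebra}, obtained by adjoining an
associative square root of $u$. Second, Antieau, Meier and Stojanoska \cite[Example 5.7]{AMS} found
ring spectra with infinitely many Brauer classes that survive every \'etale cover. Most
computations therefore concern the subgroup split by some prescribed extensions
\cite{GL,AMS,Mor}; an exception is the work of Hopkins and Lurie \cite{HL} on the $K(n)$-local Brauer
group of a Lubin--Tate spectrum. This leaves two general problems. Which extensions split all Brauer
classes? And which cohomology theory of ring spectra takes the place of \'etale cohomology? The
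search for such a theory is one of the motivations of \cite{AMS}. Even for the Picard group of a
noetherian rational ring spectrum, a global description is left open in \cite[Section 7]{Mat17}.

We solve both problems for all rational commutative ring spectra, that is, for all unbounded
commutative dg algebras in characteristic zero. No regularity, evenness or finiteness is assumed.
The relevant extensions are the descendable ones of Mathew \cite{Mat16}.

\begin{theorem}[Corollary~\ref{cor:local}, Theorem~\ref{thm:height}]\label{intro:local}
Let $A$ be an Azumaya algebra over a rational commutative ring spectrum $R$. There are
$\QQ[u^{\pm1}]$-algebras $S_0,S_1$ and a descendable map $R\to S_0\times S_1$ such that $A$ is Morita
trivial over $S_0$ and Morita equivalent to the Clifford algebra over $S_1$. In particular, $2[A]$ is
killed by a descendable extension.

In contrast, there is a commutative $\KU$-algebra with a Brauer class no positive multiple of which
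is killed by a descendable extension.
\end{theorem}

The cohomology theory comes from ordinary algebraic geometry. For a compact commutative
$\QQ$-algebra $R$, let $X_R$ be the functor $T\mapsto\Map(R,T)$ on graded rings of the form
$T=T_0[u^{\pm1}]$, with $T_0$ finitely generated. We take its cohomology in Voevodsky's h-topology,
and pass to arbitrary $R$ by filtered colimits. Let $\omega^n$ be the sheaf associated with
$T\mapsto T_{2n}$. Let $\Shbw$ be the sheaf associated with the $2$-truncated Brauer spectrum of $T$;
we will see that its homotopy sheaves in degrees $0,1,2$ are $\ZZ/2$, $\ZZ/2$ and $\Gm$. Finally, let
$N(R)$ be the fiber of the evaluation map $R\to\prod_{n\le0}\Sigma^{2n}\Gamma(X_R;\omega^n)$.

\begin{theorem}[Theorem~\ref{thm:formula}, Corollary~\ref{cor:kummer}]\label{intro:formula}
For every rational commutative ring spectrum $R$ there is a natural exact sequence
\[
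\pi_{-1}N(R)\to\Pic(R)\to\pi_1\Gamma(X_R;\Shbw)\to\pi_{-2}N(R)\to\Br(R)\to
\pi_0\Gamma(X_R;\Shbw)\to\pi_{-3}N(R).
\]
For odd $n$ there is a Kummer sequence
$0\to\Pic(R)/n\to\HH^2(X_R;\mu_n)\to\Br(R)[n]\to0$.
\end{theorem}

Thus $\Br(R)$ is assembled from $\HH^0(X_R;\ZZ/2)$, $\HH^1(X_R;\ZZ/2)$ and $\HH^2(X_R;\Gm)$, together
with a linear part built from $\HH^1(X_R;\Ga)$ and $\pi_{-2}R$. The linear part is already
interesting for the periodic ring $B[u^{\pm1}]$ on a discrete ring $B$. Call a Brauer class over this
ring \emph{exotic} if it is not \'etale-locally trivial or Clifford. The discussion following
\cite[Question 1.5]{AMS} asks whether exotic classes are absent in regular even periodic situations.
In the presence of singularities we find the following.

\begin{theorem}[Theorems~\ref{thm:lci} and~\ref{thm:artin}, Corollary~\ref{cor:curves}]\label{intro:singular}
Let $B$ be a finitely generated discrete algebra over an algebraically closed field $k$ of
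characteristic zero.
\begin{enumerate}
\item[{\rm(1)}] If $B$ is a reduced local complete intersection, there are no exotic classes.
\item[{\rm(2)}] If $B$ is Artinian local with maximal ideal $\mm$, then
$\Br(B[u^{\pm1}])\cong\ZZ/2\oplus E$, where $E$ sits in an exact sequence of $k$-vector spaces
\[0\to(\mathfrak g/[\mathfrak g,\mathfrak g])^\vee\to E\to\mm^2\to0\]
and $\mathfrak g$ is the even part of the homotopy Lie algebra of $B$.
\item[{\rm(3)}] If $\Spec B$ is an integral curve with unibranch singularities, there are no exotic
classes if and only if it is a local complete intersection.
\end{enumerate}
\end{theorem}

For example, the periodic dual numbers over $\CC$ have Brauer group $\ZZ/2\oplus\CC$, and the domain
$\CC[t^3,t^4,t^5][u^{\pm1}]$ has exotic classes. The latter example spreads out to one over $\KU$
(Example~\ref{ex:KU}). The term $\mm^2$ in (2) should be compared with the groups
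$\mm^i/\mm^{i+1}$, $i\ge2$, that occur in \cite{HL}.

The proofs rest on three results. The first is a resolution of singularities: every compact rational
ring spectrum has a descendable map to some $B[u^{\pm1}]$ with $B$ smooth. It implies that local
questions can be decided over valuation rings. This refines the construction of residue fields by
killing cells in \cite{Mat17} and the height zero case of the Nullstellensatz of Burklund, Schlank
and Yuan \cite{BSY}. (Probing a ring spectrum by its maps to even periodic rings is also the idea of
\cite{Gregoric}.) The second is the computation of the Brauer group of a periodic valuation ring, where we
shrink a generator by elementary modifications until its endomorphisms are torsion-free. The third
is descent for Azumaya algebras, for which we use results of Efimov \cite{Efimov} and Stefanich
\cite{Stefanich} on compact generation.

Our positive results are confined to characteristic zero, and they do not address the integral question about
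$\TMF$ in \cite{AMS}. The counterexample in Theorem~\ref{intro:local} is a free algebra, which suggests
the following.

\begin{question}
Does the conclusion of the first part of Theorem~\ref{intro:local}, with $\QQ[u^{\pm1}]$-algebras replaced by
$2$-periodic ones, hold for even periodic ring spectra with noetherian $\pi_0$ at every height?
\end{question}

\paragraph{Conventions.}
We fix a field $k$ of characteristic zero; for Theorems~\ref{intro:local} and~\ref{intro:formula} take
$k=\QQ$. A \emph{$k$-algebra} is an $\mathbb E_\infty$-algebra over $k$, and $\CAlg_k^\omega$ is the
$\infty$-category of compact ones. Smooth algebras are discrete. Graded commutative $k$-algebras are
regarded as dg algebras with zero differential. We write $K=k[u^{\pm1}]$ with $|u|=2$, and
\[PB=B\otimes_kK=B[u^{\pm1}].\]
For $x\in\pi_nR$, we denote by $R\kos x$ the free commutative $R$-algebra with a nullhomotopy of $x$.
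If $n$ is even, its underlying module is the cofiber $R/x$. Every functor defined on $\CAlg_k^\omega$
is extended to all $k$-algebras by filtered colimits. Truncations and homotopy groups of sheaves are
sheafified.

\section{The h-topology on rational ring spectra}

The purpose of this section is to define the topology, to identify its points, and to express its
cohomology in terms of schemes.

\subsection{The classical h-topology}

A map $R\to S$ of commutative ring spectra is \textbf{descendable} if $R$ lies in the thick
subcategory of $\Mod_R$ generated by the $S$-modules. Equivalently, if $I$ is the fiber of $R\to S$,
then $I^{\otimes e}\to R$ is null for some $e$. Descendable maps are stable under base change and
composition, and $R\to S$ is descendable whenever a composite $R\to S\to S'$ is. Both modules and
presentable linear $\infty$-categories satisfy descent along such maps. For all this see
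\cite[Section 3]{Mat16}.

By a \textbf{valuation ring} we always mean a valuation ring that contains $k$ and has algebraically
closed fraction field. Such a ring is henselian with algebraically closed residue field. By local
uniformization \cite{Zariski}, it is a filtered colimit of smooth $k$-algebras. We use the following
known facts.

\begin{theorem}\label{thm:classical}
Let $Z$ be a scheme of finite type over $k$.
\begin{enumerate}
\item[{\rm(1)}] A family of finite type morphisms $Z_i\to Z$ contains a finite h-cover if and only
if every point of $Z$ with values in a valuation ring lifts to some $Z_i$.
\item[{\rm(2)}] A map of finitely generated discrete $k$-algebras is an h-cover if and only if it is
descendable.
\item[{\rm(3)}] The h-cohomology of $Z$ with coefficients in $\ZZ/n$ is its \'etale cohomology. If $Z$
is smooth, the same holds for $\Gm$ and $\Ga$. In general $\HH^0_h(Z;\Ga)$ is the ring of functions on
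the seminormalization of $Z_{\mathrm{red}}$.
\end{enumerate}
\end{theorem}

For (1) see \cite{GoL,GK}, and for (2) see \cite[Proposition 11.25 and Theorem 11.26]{BS}. The
statements on $\Ga$ are in \cite{HJ}. Those on $\ZZ/n$ and $\Gm=\ZZ(1)[1]$ are instances of h-descent
for \'etale motivic cohomology \cite[Section 5]{CD}. Using smooth hypercovers, (3) implies that
h-cohomology with coefficients in $\ZZ/n$ or $\Gm$ is $\Af^1$-invariant for all $Z$.

\subsection{Resolutions and points}

\begin{definition}
A finite family $\{R\to S_i\}$ in $\CAlg_k^\omega$ is an \textbf{h-cover} if $R\to\prod S_i$ is
descendable. An \textbf{h-sheaf} is a sheaf for the resulting topology on
$(\CAlg_k^\omega)^{\mathrm{op}}$. We write $\Os$ for the h-sheaf of spectra $R\mapsto R$.
\end{definition}

\begin{proposition}\label{prop:resolution}
Every compact $k$-algebra $R$ admits a descendable map $R\to PB$ with $B$ smooth over $k$.
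\end{proposition}

\begin{proof}
The algebra $R$ is a retract of one built from finitely many cells, and a map with a retraction is
descendable. So we may assume that $R$ is built from finitely many cells, and induct on their number.
The map $k\to K$ is descendable because it splits as a map of modules. If $R\to PB$ is descendable and
$x\in\pi_nR$, then $R\kos x\to PB\kos x$ is descendable. It remains to treat $PB\kos x$.

If $n$ is odd, then $x=0$ in $PB$. Hence $PB\kos x$ is free over $PB$ on a class of even degree, and
is equivalent to $P(B[t])$. If $n$ is even, then $x=fu^{n/2}$ with $f\in B$, and
$PB\kos x\simeq P(B\kos f)$. The map $B\kos f\to B/(f)$ is descendable, since its source has a finite
Postnikov tower whose layers are $B/(f)$-modules. By resolution of singularities, $B/(f)$ has an
h-cover by a smooth algebra, and this is descendable by Theorem~\ref{thm:classical}(2).
\end{proof}

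\begin{lemma}\label{lem:maps}
Let $B$ be smooth and let $T$ be a graded commutative $k$-algebra concentrated in even degrees. The
map from $\Map(PB,T)$ to the set of graded algebra maps $PB\to T$ has nonempty, simply connected
fibers.
\end{lemma}

\begin{proof}
We have $\Map(PB,T)=\Map(B,T_{\ge0})\times\Map(K,T)$. As the cotangent complex of $B$ is the projective
module $\Omega^1_B$, the Postnikov tower of $T_{\ge0}$ shows that each fiber of
$\Map(B,T_{\ge0})\to\Hom(B,T_0)$ is connected with $\pi_n=\Hom_B(\Omega^1_B,T_n)$ for $n\ge1$. The
second factor is the product of the set of units in $T_2$ with $\Omega^{\infty+2}T_{\ge4}$.
\end{proof}

\begin{proposition}\label{prop:points}
Let $V$ range over valuation rings.
\begin{enumerate}
\item[{\rm(a)}] If $\{R\to S_i\}$ is an h-cover, every map $R\to PV$ extends to some $S_i$.
\item[{\rm(b)}] Sheafification does not change the value of a presheaf on $PV$.
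\item[{\rm(c)}] An h-sheaf of abelian groups that vanishes on every $PV$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), the map factors as $R\to PB\to PV$ for some smooth $B\to V$, because $R$ is compact.
Proposition~\ref{prop:resolution} gives a descendable map $PB\otimes_R\prod S_i\to PB'$ with $B'$ smooth.
The composite $g\colon PB\to PB'$ is descendable, and by Lemma~\ref{lem:maps} it is homotopic to a map of
graded rings. The descendable map $B\to PB\to PB'$ then factors through $B'$, so $B\to B'$ is
descendable. By Theorem~\ref{thm:classical}, the map $B\to V$ extends to $B'$. Since
$PB'\cong B'\otimes_BPB$, the map $PB\to PV$ extends along $g$. We obtain a map $\prod S_i\to PV$,
which factors through a single $S_i$ as $V$ is a domain.

Evaluation at $PV$ preserves colimits and finite limits of presheaves of spaces. By (a) it inverts
covering sieves, which gives (b).

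For (c), it suffices by Proposition~\ref{prop:resolution} to consider a section over $PB$ with $B$
smooth. Every map $B\to V$ factors through a smooth $B'$ such that the section vanishes on $PB'$. By
Theorem~\ref{thm:classical}, finitely many of these $PB'$ form an h-cover of $PB$.
\end{proof}

We call the values on the rings $PV$ the \textbf{stalks} of a sheaf.

\subsection{The stack of periodic points}

Let $\Ts$ be the ordinary category of finitely generated graded commutative $k$-algebras that are
concentrated in even degrees and contain a unit of degree $2$. The objects under a given $T\in\Ts$
correspond to finitely generated $T_0$-algebras, so the classical h-topology induces a topology on
$\Ts^{\mathrm{op}}$. The cohomology of the presheaf $h_T$ corepresented by $T$ is the h-cohomology of
$\Spec T_0$. We write $\Ga$, $\Gm$ and $\omega^n$ for the sheaves associated with $T_0$, $T_0^\times$
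and $T_{2n}$.

\begin{definition}
The \textbf{stack of periodic points} of $R\in\CAlg_k^\omega$ is the presheaf $X_R(T)=\Map(R,T)$ on
$\Ts^{\mathrm{op}}$. For a sheaf $G$ on $\Ts^{\mathrm{op}}$, the functors $R\mapsto\Gamma(X_R;G)$ and
$R\mapsto\HH^s(X_R;G)$ are extended to all $k$-algebras by filtered colimits.
\end{definition}

\begin{lemma}\label{lem:connective}
Let $B$ be a compact connective $k$-algebra, and let $G$ be $\ZZ/n$ or $\Gm$. The composite
\[\HH^*_h(\Spec\pi_0B;G)\to\HH^*(X_B;G)\to\HH^*(X_{PB};G)\]
is an isomorphism.
\end{lemma}

\begin{proof}
By $\Af^1$-invariance, it suffices to show that $X_{PB}=X_B\times X_K\to h_{P\pi_0B}$ is an
$\Af^1$-homotopy equivalence. We have $X_B(T)=\Map(B,T_{\ge0})$. Let $t\in T_0$ act on the ring
$T_{\ge0}$ by $t^n$ in degree $2n$. This is an $\Af^1$-homotopy from the identity of $X_B$ to the
projection onto $\Hom(\pi_0B,T_0)$. For $X_K$, scale the factor $\Omega^{\infty+2}T_{\ge4}$.
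\end{proof}

Restricting an h-sheaf to $\Ts$ and sheafifying defines a left exact functor $\rho^*$. By
Proposition~\ref{prop:points}(a) and Theorem~\ref{thm:classical}(1), the functor $R\mapsto X_R$ takes
h-covers to covers. Hence $\rho^*$ has the right adjoint $(\rho_*G)(R)=\Gamma(X_R;G)$. Note that
$\rho^*$ commutes with truncations and preserves stalks.

\begin{proposition}\label{prop:comparison}
Let $F$ be an h-sheaf of spectra concentrated in degrees $\le0$. The cofiber of $F\to\rho_*\rho^*F$ is
concentrated in degrees $\le-2$. It vanishes if $F$ is $\ZZ/n$ or $(\pi_0\Os)^\times$.
\end{proposition}

\begin{proof}
Both sheaves are bounded above, so we can check this on stalks. Write $V=\colim B$ with $B$ smooth.
The map on stalks at $V$ is the colimit of the maps $F(PB)\to\Gamma(X_{PB};\rho^*F)$. Its composite with
restriction along $h_{PB}\to X_{PB}$ becomes an equivalence in the colimit, as $\rho^*$ preserves
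stalks. So the stalk of the cofiber is the colimit of the fibers of these restriction maps. Now
$h_{PB}\to X_{PB}$ is a section of a map with simply connected fibers, by Lemma~\ref{lem:maps}. This
gives the first claim. The second follows from Lemma~\ref{lem:connective}.
\end{proof}

\section{The Picard and Brauer sheaves}

In this section we compute the stalks of the Picard and Brauer groups and deduce local triviality.

\subsection{Brauer groups of ring spectra}

Let $\ShBr(R)$ be the space of invertible compactly generated $R$-linear stable $\infty$-categories,
and $\br(R)$ the corresponding connective spectrum. Looping once and twice gives the Picard spectrum
$\pic(R)$ and the spectrum of units $\gl(R)$. The dual of a compactly generated $\infty$-category is
compactly generated, so $\ShBr(R)$ is a union of components of the space of all invertible
presentable $R$-linear $\infty$-categories. Each point of $\ShBr(R)$ has a single compact generator.
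Its endomorphism algebra is Azumaya, and in particular generates $\Mod_R$ \cite[Section 3]{AG}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[{\rm(a)}] The functor $\ShBr$ commutes with filtered colimits of commutative ring spectra.
\item[{\rm(b)}] Let $\Cs$ be an invertible presentable $R$-linear $\infty$-category and let $X\in\Cs$
be compact. Then the $R$-module $\End(X)$ is perfect. If it generates $\Mod_R$, then $X$ generates $\Cs$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\infty$-category of small idempotent complete stable $\infty$-categories is compactly generated
\cite[Corollary 4.25]{BGT}, and its compact objects contain the unit and are closed under tensor
products. In this situation compact modules commute with filtered colimits of commutative algebras,
being built from free modules by finite colimits and retracts; compare \cite[Proposition 2.4.1]{MS}.
Invertible modules are compact, and $R\mapsto\Mod_R^\omega$ commutes with filtered colimits. This gives (a).

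For (b), write $\langle-,-\rangle$ for the equivalence $\Cs^{-1}\otimes_R\Cs\simeq\Mod_R$. The functor
$\Hom(X,-)$ is $R$-linear and preserves colimits, so it is $\langle X^\vee,-\rangle$ for an object
$X^\vee\in\Cs^{-1}$. Dualizing the adjunction between $-\otimes X$ and $\Hom(X,-)$ shows that $X^\vee$
is compact. Hence $\End(X)=\langle X^\vee,X\rangle$ is compact. If $\Hom(X,Y)=0$, then
$X^\vee\boxtimes Y=0$, so $X\boxtimes X^\vee\boxtimes Y=0$. Contracting the first two factors gives
$\End(X)\otimes_RY=0$. If $\End(X)$ generates $\Mod_R$, this forces $Y=0$.
\end{proof}

\subsection{Valuation rings}

Let $\mathrm{Cl}=K\langle x\rangle/(x^2-u)$, with $|x|=1$ and zero differential. This is an Azumaya
$K$-algebra; see \cite[Example 7.2]{GL}.

\begin{theorem}\label{thm:valuation}
For a valuation ring $V$, the group $\Pic(PV)$ is $\ZZ/2$, generated by $\Sigma PV$, and the group
$\Br(PV)$ is $\ZZ/2$, generated by $\mathrm{Cl}$.
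\end{theorem}

\begin{proof}
Let $R=PV$, and let $\mm$ and $\kappa$ be the maximal ideal and residue field of $V$. We regard
homotopy groups of $R$-modules as $\ZZ/2$-graded $V$-modules. Those of a perfect module are finitely
presented, hence are sums of cyclic modules of projective dimension at most one. So every perfect
module is a finite sum of shifts of $R$ and of modules $R/f$ with $0\ne f\in\mm$. Reducing to $\kappa$
and counting dimensions gives the claim on $\Pic(R)$.

Let $A$ be an Azumaya $R$-algebra. By the K\"unneth formula, $\pi_*(A\otimes_V\kappa)$ is a
$\ZZ/2$-graded central simple $\kappa$-algebra. By \cite{Wall}, it is $\End(M)$ or
$\End(M)\otimes\mathrm{Cl}$ for a graded vector space $M$, and tensoring with $\mathrm{Cl}$ exchanges the two types. A Morita trivial algebra has the first type. So it suffices to show that $A$ is Morita
trivial if $\pi_*(A\otimes_V\kappa)=\End(M)$. We induct on $d=\dim M$.

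Suppose first that $\pi_*A$ is free. As $V$ is henselian, an even idempotent of rank one in $\End(M)$
lifts to an idempotent $e\in\pi_0A$. Then $\End_A(eA)\simeq R$, and $A$ is trivial by
Lemma~\ref{lem:basic}(b).

Otherwise, among the summands $\Sigma^iR/f$ of $A$ choose one for which $f$ has least valuation.
Represent $A$ by a dg $R$-algebra that is degreewise flat over $V$, and put $\bar V=V/f$ and
$\bar A=A/fA$. By the choice of $f$, the module $\pi_*\bar A$ is free over $\bar V$, and it reduces
to $\End(M)$ modulo $\mm$. The Bockstein $\beta[a]=[da/f]$ is an odd $\bar V$-linear derivation of
$\pi_*\bar A$. Its reduction modulo $\mm$ is nonzero because of the summand $\Sigma^iR/f$. All
derivations of $\End(M)$ are inner, so this reduction is $[b,-]$ for an odd endomorphism $b\ne0$.
Choose an even idempotent $e\in\End(M)$ of rank one with $eb\ne0$, and lift it to an idempotent
$\bar e\in\pi_0\bar A$. The summand $\bar e\bar A$ of $\bar A$ is a perfect right $A$-module, and so is
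\[X=\fib(A\to\bar e\bar A).\]

We compute $X\otimes_V\bar V$. For a $\bar V$-module spectrum $Y$, the Koszul resolution of $\bar V$
gives a natural splitting $Y\otimes_V\bar V\simeq Y\oplus\Sigma Y$. In these coordinates the base change
of $A\to\bar A$ is $a\mapsto(a,\pm\beta a)$ on homotopy groups. Thus the base change of
$A\to\bar e\bar A$ induces
\begin{equation}\label{eq:hecke}
\pi_*\bar A\to\bar e\pi_*\bar A\oplus\bar e\pi_{*-1}\bar A,\qquad a\mapsto(\bar ea,\pm\bar e\beta a),
\end{equation}
a map between free modules of ranks $d^2$ and $2d$. Modulo $\mm$ it is
$a\mapsto(ea,\pm eba\pm eab)$, which is surjective if $a\mapsto(ea,eba)$ is. Write
$e=m\otimes\phi$ with $m\in M$ and $\phi\in M^\vee$. The functionals $\phi$ and $\phi b$ are nonzero
and have opposite parities, so they are linearly independent. Hence $a\mapsto(\phi a,\phi ba)$ is onto $M^\vee\oplus M^\vee$.
By Nakayama's lemma \eqref{eq:hecke} is split surjective, and $\pi_*(X\otimes_V\bar V)$ is free of
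rank $d(d-2)$.

It follows that $\pi_*(X\otimes_V\kappa)$ is a sum of $d-2$ simple $\End(M)$-modules. So
$A'=\End_A(X)$ has $\pi_*(A'\otimes_V\kappa)=\End(M')$ with $\dim M'=d-2$. On the other hand, $X$ and
$A$ agree over the fraction field of $V$, where $A$ is nonzero. Therefore $A'$ has a free summand and
generates $\Mod_R$. By Lemma~\ref{lem:basic}(b), $X$ is a compact generator. So $A$ is Morita
equivalent to $A'$, which is trivial by induction.
\end{proof}

Let $\Shbr$ be the h-sheaf of spectra associated with $R\mapsto\br(R)$.

\begin{corollary}\label{cor:local}
We have $\pi_0\Shbr\cong\ZZ/2$, $\pi_1\Shbr\cong\ZZ/2$ and $\pi_2\Shbr\cong(\pi_0\Os)^\times$.
For every $k$-algebra $R$ and $\alpha\in\Br(R)$, there are $K$-algebras $S_0,S_1$ and a descendable map
$R\to S_0\times S_1$ under which $\alpha$ maps to $(0,[\mathrm{Cl}])$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:points}, Lemma~\ref{lem:basic}(a) and Theorem~\ref{thm:valuation}, the classes
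$\mathrm{Cl}$ and $\Sigma K$ identify the restrictions of $\pi_0\Shbr$ and $\pi_1\Shbr$ to $K$-algebras
with $\ZZ/2$. As $k\to K$ is a cover and $\ZZ/2$ has no automorphisms, both sheaves are constant. The
description of $\pi_2\Shbr$ is clear. Finally, $\alpha$ is defined over a compact algebra by
Lemma~\ref{lem:basic}(a), and there it is h-locally equal to $0$ or $[\mathrm{Cl}]$.
\end{proof}

\section{Descent for Azumaya algebras}

To compute with Corollary~\ref{cor:local}, we need to know that descent data for Brauer classes are
effective.

\begin{theorem}\label{thm:descent}
If $R\to S$ is a descendable map of $k$-algebras, then
$\ShBr(R)\simeq\Tot\ShBr(S^{\otimes_R(\bullet+1)})$.
\end{theorem}

Invertible presentable $\infty$-categories satisfy descent along $R\to S$. We therefore fix an
invertible presentable $R$-linear $\infty$-category $\Cs$, and call an $R$-algebra $R'$ \textbf{good}
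if $\Cs_{R'}=\Cs\otimes_RR'$ is compactly generated. We have to show that $R$ is good if $S$ is.
Since $\Mod_R$ is rigid, each $\Cs_{R'}$ is dualizable as a presentable stable $\infty$-category.

\begin{lemma}\label{lem:good}
An $R$-algebra $R'$ is good if
\begin{enumerate}
\item[{\rm(a)}] some $R'$-algebra whose underlying module is a nonempty finite sum of shifts of $R'$ is good, or
\item[{\rm(b)}] $R'[f^{-1}]$ and $R'\kos f$ are good for some $f$ of even degree.
\end{enumerate}
Moreover, if a filtered colimit of $R$-algebras $R_i$ is good, then some $R_i$ is good.
\end{lemma}

\begin{proof}
If $R''$ is a good $R'$-algebra that is perfect as a module, the forgetful functor
$\Cs_{R''}\to\Cs_{R'}$ preserves compact objects. So the localizing subcategory generated by its image
is generated by compact objects of $\Cs_{R'}$. In case (a) this subcategory is all of $\Cs_{R'}$. For
$R''=R'\kos f$ it is the kernel of the localization $\Cs_{R'}\to\Cs_{R'[f^{-1}]}$. Case (b) now follows
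from Efimov's theorem \cite[Proposition 6.3]{Efimov}: in a short exact sequence of presentable stable
$\infty$-categories whose functors have colimit-preserving right adjoints, if the outer terms are
compactly generated and the middle term is dualizable, then the middle term is compactly generated.

For the last claim, recall that the colimit functor $\Ind(\Cs^{\omega_1})\to\Cs$ has a left adjoint,
which identifies $\Cs$ with the kernel of a localization $\Ind(\mathscr A)\to\Ind(\mathscr B)$
preserving compact objects \cite{Efimov}. By rigidity these functors and their right adjoints are
$R$-linear, so the description persists after base change. The compact objects of $\Cs_{R'}$ thus form
the kernel of the functor of small $\infty$-categories $\mathscr A\otimes_RR'\to\mathscr B\otimes_RR'$,
and this kernel commutes with filtered colimits in $R'$. Hence a compact generator over $\colim R_i$ comes
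from a compact object $X$ over some $R_i$. The perfect module $\End(X)$ becomes a generator over the
colimit, and so already over some $R_j$. By Lemma~\ref{lem:basic}(b), $R_j$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Suppose that $S$ is good and $R$ is not. By Lemma~\ref{lem:good}, the property of not being good is
preserved by adjoining a root of a monic homogeneous polynomial in a variable of even degree, by at
least one of inverting or killing a given element of even degree, and by filtered colimits. We iterate
these operations transfinitely and replace $S$ by its base change. We may thus assume that every
homogeneous element of even degree in $\pi_*R$ is zero or invertible, and that every such polynomial has a root.
Then $\pi_{\mathrm{even}}R$ is $F=\kappa$ or $F=P\kappa$, for an algebraically closed field $\kappa$. Since
$\kappa$ is ind-\'etale over a purely transcendental extension of $\QQ$, the inclusion of the even part
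is realized by a map $F\to R$. Let $W=\pi_{\mathrm{odd}}R$.

\emph{Step 1: $R$ is the trivial square-zero extension $F\oplus W$.}
The bar-cobar resolution presents $F\oplus W$ as the Chevalley--Eilenberg algebra
$\Sym_F(\Sigma^{-1}\mathfrak c)$ of the cofree conilpotent Lie coalgebra $\mathfrak c$ on $\Sigma W$.
Since $\Sigma W$ is even, all generators are odd. The differential of a generator is quadratic in
generators of smaller word length. So $F\oplus W$ is built from $\Sym_F(W)$ by successively killing
nilpotent classes of even degree. All such classes vanish in $R$. Therefore $\Sym_F(W)\to R$ extends to
a map $F\oplus W\to R$, which is an equivalence.

In particular we have a map $R\to F$ whose fiber $W$ is an $F$-module, so that it is descendable.

\emph{Step 2: we may assume that $\Cs_F\simeq\Mod_F$.}
If $F=\kappa$, this follows from $\Br(\kappa)=0$ and Stefanich's theorem that every invertible
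presentable stable $\infty$-category over a truncated connective ring spectrum comes from an Azumaya
algebra \cite{Stefanich}. Let $F=P\kappa$. The $F$-algebra $S\otimes_RF$ is good and nonzero. By
Lemma~\ref{lem:good}, some nonzero compact $F$-algebra $F'$ is good. By
Proposition~\ref{prop:resolution} over $\kappa$ and Hilbert's Nullstellensatz, there is a map of
$\kappa$-algebras $F'\to F$. The composite $F\to F'\to F$ is an equivalence, so $F$ is good. After
twisting $\Cs$ by a Clifford algebra if necessary, Theorem~\ref{thm:valuation} gives the claim.

\emph{Step 3: $\Cs$ is trivial.}
Let $R^\bullet$ be the \v Cech nerve of $R\to F$. By Step 2 and descent, $\Cs$ is classified by an
element of $\pi_{-1}\Tot\pic(R^\bullet)$. By Step 1, each $R^n$ is a free $F$-algebra on classes of even
degree. So $(\pi_0R^n)^\times=\kappa^\times$. We also have $\Pic(R^n)=\Pic(F)$. To see this, reduce to
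finitely many generators. After the faithfully flat base change to $K$ (if $F=\kappa$), the ring is even periodic and
regular, so invertible modules have invertible homotopy groups \cite{BR}, \cite[Theorem 2.4.6]{MS}.
And an invertible graded module over a graded polynomial ring is a shift of the free one.

Thus $\pi_0\pic(R^\bullet)$ and $\pi_1\pic(R^\bullet)$ are constant cosimplicial groups. For the higher
homotopy groups, tensor the cofiber sequence $R\to F\to\Sigma W$ with $R^\bullet$. All three terms become
even, so we get a short exact sequence of cosimplicial homotopy groups. The last two have no higher
cohomology, since $F$ and $\Sigma W$ are $F$-modules. Hence $\HH^s(\pi_*R^\bullet)=0$ for $s\ge2$.
The spectral sequence of $\Tot\pic(R^\bullet)$ is therefore concentrated in $s\le1$, and
$\HH^1(\pi_0\pic(R^\bullet))=0$. So $\pi_{-1}\Tot\pic(R^\bullet)=0$ and $\Cs\simeq\Mod_R$. This
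contradicts the assumption that $R$ is not good.
\end{proof}

\section{The Picard and Brauer groups of a rational ring spectrum}

We now put the pieces together. The remaining input is the rational logarithm (compare \cite{Rezk}),
whose naturality we recall.

\begin{lemma}\label{lem:log}
For rational $R$ there is a natural equivalence of spectra $\tau_{\ge1}\gl(R)\simeq\tau_{\ge1}R$.
\end{lemma}

\begin{proof}
A connected rational spectrum $Y$ is functorially determined by the presheaf
$M\mapsto\Map(\Sigma M,Y)$ on finite-dimensional $\QQ$-vector spaces. For our two spectra, these
presheaves are the spaces of algebra maps to $R$ from the group algebra $\QQ[BM]$ and from
$\Sym(\Sigma M)$. Let $[2]$ be the endomorphism of $\QQ[BM]$ induced by doubling on $M$. It acts by
$2^n$ on $\pi_n=\Lambda^nM$. So $\tau_{\ge1}\fib([2]-2)\simeq\Sigma M$, and the resulting natural map
$\Sym(\Sigma M)\to\QQ[BM]$ is an equivalence.
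\end{proof}

Put $\Shbw=\rho^*\tau_{\le2}\Shbr$. By Corollary~\ref{cor:local}, its homotopy sheaves are $\ZZ/2$,
$\ZZ/2$ and $\Gm$. Put $\Qs=\rho^*\tau_{\le0}\Os$. This is the sheafification of
$T\mapsto\tau_{\le0}T$, namely $\prod_{n\le0}\Sigma^{2n}\omega^n$. We define
\[\Ns=\tau_{\ge1}\Os\qquad\text{and}\qquad N(R)=\fib\bigl(R\to\Gamma(X_R;\Qs)\bigr).\]
Both take values in $k$-modules. By definition, $N(R)$ is computed by the long exact sequence
\begin{multline}\label{eq:N}
\pi_0R\to\HH^0(X_R;\Ga)\to\pi_{-1}N(R)\to\pi_{-1}R\to\HH^1(X_R;\Ga)\\
\to\pi_{-2}N(R)\to\pi_{-2}R\to\HH^2(X_R;\Ga)\oplus\HH^0(X_R;\omega^{-1})\to\pi_{-3}N(R)\to\cdots.
\end{multline}

\begin{theorem}\label{thm:formula}
Let $R$ be any $k$-algebra. Then $\tau_{\ge0}(\Shbr(R))\simeq\br(R)$, and there is a natural fiber
sequence
\[\Sigma^2\Ns(R)\to\Shbr(R)\to\Gamma(X_R;\Shbw).\]
The map $\Ns(R)\to N(R)$ is an isomorphism on $\pi_i$ for $i\ge-2$ and is injective on $\pi_{-3}$.
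Consequently there is a natural exact sequence
\[
\pi_{-1}N(R)\to\Pic(R)\to\pi_1\Gamma(X_R;\Shbw)\to\pi_{-2}N(R)\to\Br(R)\to
\pi_0\Gamma(X_R;\Shbw)\to\pi_{-3}N(R).
\]
\end{theorem}

\begin{proof}
All terms commute with filtered colimits, so we may assume that $R$ is compact. By
Theorem~\ref{thm:descent}, $\ShBr$ is an h-sheaf of spaces. As $\Omega^\infty$ commutes with
sheafification, the first claim follows. Lemma~\ref{lem:log} gives
$\tau_{\ge3}\Shbr\simeq\Sigma^2\Ns$. By Corollary~\ref{cor:local} and
Proposition~\ref{prop:comparison}, the map $\tau_{\le2}\Shbr\to\rho_*\Shbw$ is an equivalence. This gives
the fiber sequence. Finally, Proposition~\ref{prop:comparison} shows that the cofiber of
$\tau_{\le0}\Os\to\rho_*\Qs$ lies in degrees $\le-2$. So the cofiber of $\Ns(R)\to N(R)$ lies in degrees
$\le-3$.
\end{proof}

\begin{corollary}\label{cor:kummer}
For every $k$-algebra $R$ and odd $n$, there is an exact sequence
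\[0\to\Pic(R)/n\to\HH^2(X_R;\mu_n)\to\Br(R)[n]\to0.\]
If $k$ is algebraically closed and $R$ is compact, then $\Pic(R)/n$ and $\Br(R)[n]$ are finite for all $n\ge1$.
\end{corollary}

\begin{proof}
Since $\Ns(R)$ is rational, $\Shbr(R)/n\simeq\Gamma(X_R;\Shbw/n)$. For odd $n$ we have
$\Shbw/n\simeq\Sigma^3\mu_n$, and the sequence follows by taking $\pi_1$. For the second claim it is
enough that the groups $\HH^s(X_R;\ZZ/n)$ be finite for all $n$. By Proposition~\ref{prop:resolution}, $R$ has a
hypercover by algebras $PB$ with $B$ smooth, and for these finiteness follows from
Lemma~\ref{lem:connective}.
\end{proof}

We call the image in $\pi_{-2}R$ of an element of $\pi_{-2}N(R)$ its \textbf{potential}.

\begin{lemma}\label{lem:potential}
If $R$ is a $K$-algebra and $x,y\in\pi_0R$ are nilpotent, then $xyu^{-1}$ is a potential.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:points}, the sheaf $\pi_0\Os$ is reduced and $\pi_1\Os=0$. So $x$ and $y$ lift
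to $\pi_0$ of $(\tau_{\ge1}\Os)(R)=(\tau_{\ge2}\Os)(R)$. For degree reasons, $u^{-1}$ lifts to $\pi_{-2}$ of
$(\tau_{\ge-2}\Os)(R)$. As the Whitehead filtration is multiplicative, $xyu^{-1}$ lifts to $\pi_{-2}$ of
$(\tau_{\ge2}\Os)(R)=\Ns(R)$.
\end{proof}

\begin{remark}
The terminology is borrowed from matrix factorizations, for which see \cite{Preygel}. Let $x,y$ be
nilpotent elements of a discrete algebra $B$, and let $\delta$ be the odd endomorphism of
$PB\oplus\Sigma PB$ with entries $x$ and $yu^{-1}$. Although $\delta^2=xyu^{-1}$ need not vanish,
$[\delta,-]$ is a differential on the endomorphism algebra. The underlying module of this dg algebra
is the Koszul complex on $x,y$, which generates $\Mod_{PB}$, and so the algebra is Azumaya. We will not use these algebras,
but they are the examples to keep in mind.
\end{remark}

\section{Applications to periodic rings}

We apply Theorem~\ref{thm:formula} to $PB$, where $B$ is a finitely generated discrete $k$-algebra.
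In this section $k$ is algebraically closed. Thus $K=Pk$ is one of the points of
Proposition~\ref{prop:points}. In particular $\Ns(K)=\tau_{\ge1}K$ and $\Shbr(K)=\br(K)$.

\subsection{Reduced complete intersections}

\begin{lemma}\label{lem:split}
For compact $R$, the map $N(R)\to N(PR)$ has a retraction.
\end{lemma}

\begin{proof}
For $T\in\Ts$, the degree zero part of $PT=T\otimes_kK$ is a Laurent polynomial ring over $T_0$. So
$T\mapsto\Qs(PT)$ is a bounded above sheaf. By Theorem~\ref{thm:classical}(3), it agrees with
$\tau_{\le0}PT$ when $T_0$ is smooth. It is therefore the sheafification of $T\mapsto\tau_{\le0}PT$. The
$k$-linear retraction $K\to k$ gives natural retractions $PT\to T$, and hence $\Qs(PT)\to\Qs(T)$. As
each map $R\to T$ induces a map $PR\to PT$, we obtain a retraction
\[\Gamma(X_{PR};\Qs)\to\Gamma(X_R;\Qs\circ P)\to\Gamma(X_R;\Qs).\]
It is compatible with the retraction $PR\to R$.
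\end{proof}

\begin{theorem}\label{thm:lci}
If $B$ is a reduced local complete intersection, then every class in $\Br(PB)$ is \'etale-locally
trivial or Clifford.
\end{theorem}

\begin{proof}
The claim is \'etale-local on $B$. We may thus assume throughout that
$B=k[x_1,\dots,x_n]/(f_1,\dots,f_c)$ for a regular sequence, so that $B$ is compact. By
Lemma~\ref{lem:connective}, $\HH^*(X_{PB};\ZZ/2)$ is the \'etale cohomology of $B$. After passing to an
\'etale cover and subtracting Clifford classes, our class therefore lifts to $\pi_0$ of
$(\tau_{\ge2}\Shbr)(PB)$. We will show that it comes from $\Br(B)$, whose elements are \'etale-locally
trivial by \cite{Toen}. Consider the exact sequences
\[\pi_{-2}N(R)\to\pi_0\bigl((\tau_{\ge2}\Shbr)(R)\bigr)\to\HH^2(X_R;\Gm)\to\pi_{-3}N(R)\]
for $R=B$ and $R=PB$. The map between them is surjective on the third terms by
Lemma~\ref{lem:connective} and injective on the fourth terms by Lemma~\ref{lem:split}. By the four
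lemma, it suffices to prove surjectivity on the first terms.

As $B$ is reduced, $\pi_{-2}PB$ injects into $\HH^0(X_{PB};\omega^{-1})$. By \eqref{eq:N}, we have
$\pi_{-2}N(PB)=\HH^1(X_{PB};\Ga)$. The map $\HH^1_h(\Spec B;\Ga)\to\HH^1(X_{PB};\Ga)$ factors through
$\HH^1(X_B;\Ga)$, so it is enough to show that it is surjective.

Consider the projection $X_{PB}\to h_{PB}$, which has a section. Up to a simply connected factor coming from $X_K$,
its fiber over a $T$-point is the fiber of a map
$(\Omega^\infty T_{\ge2})^n\to(\Omega^\infty T_{\ge2})^c$, given on $\pi_2$ by the Jacobian matrix. So the
fibers are connected, and their sheaf $\pi$ of fundamental groups is the cokernel of the Jacobian
$\Ga^n\to\Ga^c$ over $\Spec B$. We get an exact sequence
\[\HH^1_h(\Spec B;\Ga)\to\HH^1(X_{PB};\Ga)\to\Hom(\pi,\Ga).\]
A homomorphism $\pi\to\Ga$ is determined by a function on the seminormalization of $\Af^c_B$. This
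function vanishes over the smooth locus of $B$, where $\pi=0$. The smooth locus is dense, so
$\Hom(\pi,\Ga)=0$.
\end{proof}

\subsection{Artinian rings}

Let $B$ be an Artinian local $k$-algebra with maximal ideal $\mm$ and residue field $k$. Recall from
\cite[Section 10]{Avramov} that $\Ext_B^*(k,k)$ is the enveloping algebra of a graded Lie algebra,
the \textbf{homotopy Lie algebra} of $B$. The dual Hopf algebra $\Tor^B_*(k,k)$ is free as a graded
commutative algebra, so $k\otimes_Bk$ is a free $k$-algebra on generators of positive degree. Let
$\mathfrak g$ be the even part of the homotopy Lie algebra, and let $(-)^\vee$ denote the graded dual.

\begin{theorem}\label{thm:artin}
There is a decomposition $\Br(PB)\cong\ZZ/2\oplus E$ and an exact sequence of $k$-vector spaces
\[0\to(\mathfrak g/[\mathfrak g,\mathfrak g])^\vee\to E\to\mm^2\to0.\]
Moreover, let $Z$ be the component of the residue map in $\Map_K(PB,K)$. If a class in
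$\HH^1(X_{PB};\Ga)$ has nonzero restriction to $\HH^1(Z;k)$, then its image in $\Br(PB)$ has infinite order.
\end{theorem}

\begin{proof}
Let $R=PB$. The residue map $R\to K$ is descendable; let $R^\bullet$ be its \v Cech nerve. Each $R^n$ is
obtained by applying $P$ to a free algebra on generators of positive degree. By
Lemma~\ref{lem:connective}, the cosimplicial spectrum $\Gamma(X_{R^\bullet};\Shbw)$ is constant with value
$\tau_{\le2}\br(K)$. We totalize the fiber sequences of Theorem~\ref{thm:formula} and use
Theorem~\ref{thm:descent}. The classes $\Sigma R$ and $\mathrm{Cl}$ split the long exact sequence, giving
\[\Br(R)\cong\ZZ/2\oplus E,\qquad E=\pi_{-2}\Tot\Ns(R^\bullet).\]
Put $Q=\Tot(\tau_{\le0}\Os)(R^\bullet)$. Then $\Tot\Ns(R^\bullet)$ is the fiber of $R\to Q$, so there is an
exact sequence
\[0\to\pi_{-1}Q\to E\to\pi_{-2}R=Bu^{-1}.\]

Since $(\tau_{\le0}\Os)(R^0)=\tau_{\le0}K$ has no $\pi_{-1}$, the group $\pi_{-1}Q$ is the first
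cohomology of the cosimplicial group $\HH^0(X_{R^\bullet};\Ga)$; here we use
Proposition~\ref{prop:comparison}. Now $R^n$ is a filtered colimit of algebras $PD\otimes\Lambda$, with
$D$ a polynomial ring and $\Lambda$ free on odd classes. The map $X_{PD\otimes\Lambda}\to h_{PD}$ has
connected fibers, so $\HH^0(X_{R^n};\Ga)=(\pi_0R^n)_{\mathrm{red}}$. These rings form the cobar complex of
the quotient of $\Tor_*^B(k,k)$ by the ideal generated by its odd part. This Hopf algebra is dual to
the enveloping algebra of $\mathfrak g$. So $\pi_{-1}Q$ is its space of primitives,
$(\mathfrak g/[\mathfrak g,\mathfrak g])^\vee$.

The image of $E\to Bu^{-1}$ contains $\mm^2u^{-1}$ by Lemma~\ref{lem:potential}. For the converse, note
that $\Map_K(R^\bullet,K)$ is the \v Cech nerve of the base point of $Z$, so its realization is $Z$.
Evaluating sections at maps to $K$, we obtain a map of fiber sequences from
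$\Tot\Ns(R^\bullet)\to R\to Q$ to
\[(\tau_{\ge1}K)^Z\to K^Z\to(\tau_{\le0}K)^Z.\]
Now $P(k[\epsilon]/\epsilon^2)\simeq K^{S^2}$ as augmented $K$-algebras. So each $k$-algebra map
$B\to k[\epsilon]/\epsilon^2$ gives a map $S^2\to Z$. As $\pi_{-2}(\tau_{\ge1}K)^{S^2}=0$, we conclude that
if $wu^{-1}$ is in the image of $E$, then $w$ is killed by all maps $B\to k[\epsilon]/\epsilon^2$. This
means that $w\in\mm^2$.

For the last claim, the restriction to $\HH^1(Z;k)=\pi_{-1}(\tau_{\le0}K)^Z$ and the map to $\Br(R)$ both
factor through $\pi_{-1}Q$, which is a subgroup of $E$.
\end{proof}

\begin{example}
For $B=k[x]/x^n$ with $n\ge2$, the Lie algebra $\mathfrak g$ is one-dimensional. Hence
$\Br(PB)\cong\ZZ/2\oplus k^{n-1}$. As $B$ is strictly henselian, all classes outside $\ZZ/2$ are exotic.
\end{example}

\subsection{Exotic classes on domains}

Exotic classes also occur without nilpotents. Let $\mm=(x_1,\dots,x_n)\subset k[x_1,\dots,x_n]$, let
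$I=(f_1,\dots,f_r)\subseteq\mm$, and let $B=k[x_1,\dots,x_n]/I$.

\begin{proposition}\label{prop:exotic}
Let $B\to\tilde B$ be a finite map inducing a universal homeomorphism on spectra. Suppose that
$g_1,\dots,g_r\in\tilde B$ satisfy
\[\textstyle\sum g_i\,df_i=0\text{ in }\tilde B^n\qquad\text{and}\qquad f=\sum g_i(0)f_i\notin\mm I.\]
Then $\Br(PB)$ contains a class no positive multiple of which is \'etale-locally trivial.
\end{proposition}

\begin{proof}
Let $B_1=k[x_1,\dots,x_n]\kos(f_1,\dots,f_r)$. This is compact and connective with $\pi_0B_1=B$. Its
cotangent complex $L$ is the cofiber of the Jacobian $B_1^r\to B_1^n$, so the $g_i$ define a class
$\gamma\in\pi_1(L\otimes_{B_1}\tilde B)$.

The map $\Spec\tilde B\to\Spec B$ is bijective on points with values in valuation rings, so it is an
isomorphism of h-sheaves. Thus $X_{PB_1}$ has the same cohomology as its base change to $\tilde B$. A
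$T$-point of this base change provides a map $\tilde B\to T_0$, a generator of $T_2$, and a map
$B_1\to T_{\ge0}\to T_0\oplus\Sigma^2T_2$ to a trivial square-zero extension. The last map amounts to a
derivation $L\otimes_{B_1}T_0\to\Sigma^2T_2$. Composing it with $\gamma$ gives a point of
$\Map_{T_0}(\Sigma T_0,\Sigma^2T_2)\simeq K(T_0,1)$, naturally in $T$. This defines a class
$\chi\in\HH^1(X_{PB_1};\Ga)$. Let $\alpha\in\Br(PB)$ be its image.

Put $I'=I+\mm^N$ and $B'=k[x_1,\dots,x_n]/I'$. By the Artin--Rees lemma, $f\notin\mm I'$ for large $N$.
So $\gamma$ has nonzero image $f$ in $\pi_1(L_{B'}\otimes_{B'}k)\subseteq I'/\mm I'$. With $Z$ as in
Theorem~\ref{thm:artin} for $B'$, the restriction of $\chi$ to $Z$ is the composite of
\[\pi_1Z=\pi_0\Map(k\otimes_{B'}k,k[u])\to\pi_0\Map(k\otimes_{B'}k,k\oplus\Sigma^2k)
=\pi_1(L_{B'}\otimes_{B'}k)^\vee\]
with evaluation at $f$. The displayed map is surjective because $k\otimes_{B'}k$ is free. By
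Theorem~\ref{thm:artin}, $\alpha$ has infinite order in $\Br(PB')$. Every \'etale cover of $B$ has a
section over $B'$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:curves}
Let $B$ be a one-dimensional domain whose normalization is bijective on spectra. Then $PB$ has no
exotic Brauer classes if and only if $B$ is a local complete intersection.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:lci}. Suppose that $B$ is not a complete intersection at $\mm$, so that
$\dim I/\mm I>n-1$. Let $\tilde B$ be the normalization. The Jacobian $\tilde B^r\to\tilde B^n$ has generic
rank $n-1$. As $\tilde B$ is a Dedekind domain, its kernel is a direct summand of corank $n-1$. The fiber
of this kernel at $0$ has codimension $n-1$ in $k^r$, so it is not killed by the surjection
$k^r\to I/\mm I$. Proposition~\ref{prop:exotic} applies, and the class it provides is exotic since
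$\mathrm{Cl}$ has order two.
\end{proof}

\begin{example}\label{ex:KU}
Let $M\subset\ZZ$ be the monoid generated by $3,4,5$. The curve $\overline\QQ[M]$ is unibranch and not a
local complete intersection. The ring $P(\overline\QQ[M])$ is the filtered colimit of the rings
$\KU_D\otimes\Sigma^\infty_+M$, where $D\subset\overline\QQ$ ranges over the \'etale $\ZZ$-algebras and $\KU_D$ is
the corresponding \'etale extension of $\KU$. By Lemma~\ref{lem:basic}(a), one of these has a Brauer class
no positive multiple of which is \'etale-locally trivial. It is an even periodic ring spectrum whose
$\pi_0=D[t^3,t^4,t^5]$ is a finitely generated domain, flat over $\ZZ$.
\end{example}

\section{Failure at height one}

We finish by showing that Corollary~\ref{cor:local} needs its hypothesis on the characteristic. At height
one, an extension that splits a Brauer class has to kill its logarithm, and with it all power
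operations on the logarithm. These may generate an ideal that is not nilpotent.

\begin{theorem}\label{thm:height}
Let $R$ be the free commutative $\KU$-algebra on four classes $\xi_1,\dots,\xi_4$ of degree $-1$. There
are an integer $m\ge1$ and a class $\alpha\in\Br(R[1/m])$ no positive multiple of which is killed by a
descendable extension of $R[1/m]$.
\end{theorem}

\begin{proof}
Take $k=\QQ$, so that $R\otimes\QQ$ is a $K$-algebra. In it, $u\xi_1\xi_2$ and $u\xi_3\xi_4$ are nilpotent
elements of $\pi_0$. By Lemma~\ref{lem:potential}, $w=u\xi_1\xi_2\xi_3\xi_4$ is the potential of some
$\nu\in\pi_{-2}\Ns(R\otimes\QQ)$. By Lemma~\ref{lem:basic}(a), the image of $\nu$ in $\Br(R\otimes\QQ)$
lifts to a class $\alpha\in\Br(R[1/m])$ for some $m$.

Suppose that $c\alpha$ is killed by $R[1/m]\to S$, where $c\ge1$ and the fiber $I$ of this map has
$I^{\otimes e}\to R[1/m]$ null. Choose a prime $p\nmid m$. Choose distinct powers $n_{ij}\ge3$ of $3$, for
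$1\le i\le4$ and $1\le j\le e$, and put $Y=\prod S^{n_{ij}}$. Each group $\HH^n(Y;\QQ)$ has dimension at most
one. Let $\xi_{ij}\in\pi_{-1}\KU_p^Y$ be pulled back from a generator on $S^{n_{ij}}$, where $\KU_p$
is $p$-complete K-theory. Define
\[R[1/m]\to\KU_p^Y,\qquad\xi_i\mapsto\textstyle\sum_j\xi_{ij},\]
and let $S'$ be the base change of $S$. Let $J$ be the kernel of $\pi_0\KU_p^Y\to\pi_0L_{K(1)}S'$. Elements of
$J$ lift to the $K(1)$-localization of the base change of $I$, so $J^e=0$. The ideal $J$ is stable
under the Adams operation $\psi^p$, which is a natural operation on $K(1)$-local commutative ring
spectra. As $\psi^p$ acts on $\HH^{2n}$ by $p^n$, the ideal $J[1/p]$ of $\HH^{\mathrm{even}}(Y;\QQ_p)$ is
homogeneous.

The Bousfield--Kuhn equivalence $L_{K(1)}\gl(A)\simeq L_{K(1)}A$ gives a natural map
$\ell\colon\br(A)\to\Sigma^2L_{K(1)}A$ for commutative ring spectra $A$. For $A=\KU_p$, Rezk's formula
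\cite[Theorem 1.9]{Rezk} shows that $\ell$ is multiplication by $1-p^{j-1}$ on $\pi_{2j+2}$ for $j\ge1$. So it is
injective on $\pi_n$ for $n\ge6$. Let $\alpha_Y$ be the image of $\alpha$ over $\KU_p^Y$. By naturality,
$cu\,\ell(\alpha_Y)\in J$.

We determine the homogeneous components of this element. The class $\alpha_Y$ defines an element of
$\pi_0\br(\KU_p)^Y$, with rational components in the groups $\HH^n(Y;\pi_n\br(\KU_p)\otimes\QQ)$, and
$\ell(\alpha_Y)$ is obtained by applying $\ell$ to these. Map $\KU_p$ to $L=P\overline\QQ_p$. By
Proposition~\ref{prop:points}, $\Ns(L)=\tau_{\ge1}L$. The image of $\alpha_Y$ in $\pi_0\br(L)^Y$ is thus the
image of $\nu$ under
\[\pi_{-2}\Ns(R\otimes\QQ)\to\pi_{-2}(\tau_{\ge1}L)^Y\cong\pi_0(\tau_{\ge3}\br(L))^Y\to\pi_0\br(L)^Y.\]
So for $n\ge3$, its component in $\HH^n$ is nonzero exactly when that of $w$ is. It follows that for
$n\ge6$ the component of $\ell(\alpha_Y)$ in $\HH^n$ is nonzero whenever that of $w$ is.

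For each $j$, the monomial $\xi_{1j}\xi_{2j}\xi_{3j}\xi_{4j}$ occurs in $w$, and it spans the cohomology
of $Y$ in its degree, which is at least $12$. Hence its cohomology class lies in $J[1/p]$. The product of
these $e$ classes generates the top cohomology of $Y$. This contradicts $J^e=0$.
\end{proof}

\end{document}
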